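\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tautwo}{\tau^{(2)}}
\newcommand{\fk}{\operatorname{det}_{\mathcal{N}(\Gamma)}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wti}{\widetilde}

\begin{document}

\title{The ribbon predecessors of a knot have bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57K32, 57Q10}
\keywords{Ribbon concordance, $L^2$-torsion, duality, hyperbolic volume}

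\begin{abstract}
We bound the volume of any knot that is ribbon concordant to a knot $K$ linearly in the crossing number of $K$. The proof rests on a Fox--Milnor formula for the $L^2$-torsion.
\end{abstract}

\maketitle

%=====================================
\section{Introduction}

A \emph{ribbon concordance} from a knot $J$ to a knot $K$ is a smooth annulus in $S^3\times[0,1]$, bounded by $J\times\{0\}$ and $K\times\{1\}$, on which the height is a Morse function without local maxima. If one exists, then we write $J\leq K$ and call $J$ a \emph{predecessor} of $K$. This relation was introduced by Gordon~\cite{Go81}, and Agol~\cite{Ag22} proved that it is a partial order.

The \emph{volume} $\Vol(K)$ of a knot is the sum of the volumes of the hyperbolic pieces in the JSJ decomposition of its exterior $X_K$. Up to a universal factor it is the Gromov norm of $X_K$. Gordon~\cite[Section~6]{Go81} asked whether $J\leq K$ implies $\Vol(J)\leq\Vol(K)$, and Baldwin--Sivek~\cite{BS25} conjectured that each knot has only finitely many predecessors. Either statement would imply that the predecessors of a given knot have bounded volume.

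The purpose of this paper is to prove this boundedness for all knots. We write $c(K)$ for the crossing number of $K$.

\begin{theorem}\label{mainthm}
Let $K$ be a non-trivial knot. Then every predecessor $J$ of $K$ satisfies
\[
\Vol(J)\leq 6\pi\log(2)\cdot\big(c(K)-1\big).
\]
\end{theorem}

All earlier volume bounds that we know of require $J$ to be fibered. Baldwin--Sivek~\cite{BS25} and Baldwin--Hanselman--Sivek~\cite{BHS26} used the relation between knot Floer homology and fixed points of the monodromy to bound the volume and the number of the fibered predecessors of a knot. Agol--Ren~\cite{AR26} answered Gordon's question when $K$, and therefore also $J$, is fibered.

We do not prove Gordon's inequality or the finiteness conjecture in full. But we obtain the following versions of both, in which only short geodesics and a multiplicative constant remain to be dealt with.

\begin{corollary}\label{cor:thick}
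Let $\epsilon>0$.
\begin{enumerate}
\item Every knot has only finitely many hyperbolic predecessors with systole at least $\epsilon$.
\item There is a constant $C_\epsilon$ such that $\Vol(J)\leq C_\epsilon\cdot\Vol(K)$ whenever $K$ is a hyperbolic knot with systole at least $\epsilon$ and $J\leq K$.
\end{enumerate}
\end{corollary}

Our starting point is the duality theorem that Dubois--Friedl--L\"uck~\cite{DFL14} used to prove the symmetry of the $L^2$-Alexander torsion. Milnor~\cite{Mi62} observed that duality for Reidemeister torsion explains the symmetry of the Alexander polynomial in dimension three and the Fox--Milnor condition in dimension four. In the same way we apply the $L^2$-version to the exterior $W$ of a ribbon concordance. The outcome is the following formula. The notation is explained in Section~\ref{sec:duality}.

\begin{theorem}\label{thm:foxmilnor}
Let $J\leq K$. Then there exist a sofic group $\Gamma$, a homomorphism $\gamma\colon\pi_1(X_K)\to\Gamma$ through which the abelianization factors, and a square matrix $A$ over $\Z[\Gamma]$, such that $X_K$ is $L^2$-acyclic with respect to $\gamma$ and
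\[
\tautwo(X_K,\gamma)=\exp\Big(\frac{\Vol(J)}{6\pi}\Big)\cdot\fk(A)^2.
\]
\end{theorem}

The left-hand side can be estimated from a diagram of $K$, and $\fk(A)\geq1$ because $\Gamma$ is sofic. This gives Theorem~\ref{mainthm}. The corresponding statement for the Alexander polynomial is that $\Delta_J$ divides $\Delta_K$, see~\cite{Gi84,FP20}.

Most of the work goes into the choice of $\Gamma$. We need a quotient of $\pi_1(W)$ which is sofic, into which $\pi_1(X_J)$ injects, and over which $(W,X_J)$ is $L^2$-acyclic. The solvable quotients used by Cochran--Orr--Teichner~\cite{COT03} have the first and the third property, but they see only the abelianization of $\pi_1(X_J)$ if $\Delta_J=1$. The unitary representations used by Gordon and Agol give the first two properties, but no control over the third. We get all three by showing that every essential loop in a knot exterior is eventually unwound by any tower of abelian covers of compact subsets (Theorem~\ref{thm:unwind}). The use of such towers to solve equations over groups is due to Howie~\cite{Ho81}. The proof of Theorem~\ref{thm:unwind} is an induction along Gabai's sutured manifold decompositions~\cite{Ga83}, with Juh\'asz's sutured Floer homology~\cite{Ju08,Ju10} as the measure of complexity.

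\medskip

Here is an outline of the paper. In Section~\ref{sec:towers} we introduce towers and prove a gluing theorem for them, which we apply to sutured manifolds and knot exteriors in Section~\ref{sec:sutured}. The group $\Gamma$ is constructed in Section~\ref{sec:group}. In Section~\ref{sec:duality} we deduce Theorem~\ref{thm:foxmilnor} from duality, and in Section~\ref{sec:proof} we prove Theorem~\ref{mainthm} and Corollary~\ref{cor:thick}.

\subsection*{Conventions.}
Manifolds are smooth and oriented. By a complex we mean a CW-complex. Complexes and covering spaces may be disconnected. Homology and cohomology have rational coefficients unless other coefficients are shown. A lift of a loop is always required to be a closed loop.

%=====================================
\section{Towers}\label{sec:towers}

%=====================================
\subsection{Unwindable complexes}

In this section we fix a connected complex $X$, which will later be a knot exterior. Every complex $Y$ comes with a map to $X$, and all attaching maps are compatible with these maps. A loop in $Y$ is called \emph{essential} if its image in $X$ is not null-homotopic.

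A \emph{tower} over $Y$ is an infinite sequence
\[
Y\supset Y_0\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots
\]
of finite connected complexes such that $Y_0$ is a subcomplex of $Y$, each $Y_{n+1}$ is a subcomplex of a covering space of $Y_n$, and each map $H_1(Y_{n+1})\to H_1(Y_n)$ is zero. A loop in $Y$ has only finitely many lifts to any given $Y_n$. It \emph{survives} in the tower if it lifts to every $Y_n$. We call $Y$ \emph{unwindable} if no essential loop survives in any tower over $Y$.

For a finite connected complex $Y$, the \emph{free abelian cover} is the connected regular cover with deck group $H_1(Y;\Z)/\mathrm{torsion}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Suppose that $f\colon Y'\to Y$ sends essential loops to essential loops. If $Y$ is unwindable, then so is $Y'$.
\item Let $\wti{Y}\to Y$ be a regular cover with free abelian deck group. If every finite subcomplex of $\wti{Y}$ is unwindable, then so is $Y$.
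\item Let $Y'$ be obtained from an unwindable complex $Y$ by adding finitely many $0$-cells and $1$-cells. Then $Y'$ is unwindable.
\end{enumerate}
\end{lemma}

By (1), the property passes to subcomplexes and covers, and it is invariant under homotopy equivalences that commute up to homotopy with the maps to $X$. In particular it does not depend on the cell structure.

\begin{proof}
(1) Given a tower $(Y_n')$ over $Y'$ we construct a tower $(Y_n)$ over $Y$ with compatible maps $Y_n'\to Y_n$. Let $Y_0$ be a finite connected subcomplex containing $f(Y_0')$. Inductively, the map $Y_{n+1}'\to Y_n'\to Y_n$ is zero on $H_1$, so it lifts to the free abelian cover of $Y_n$. Let $Y_{n+1}$ be a finite connected subcomplex containing the image of the lift. If a loop survives in $(Y_n')$, then its image survives in $(Y_n)$.

(2) Let $(Y_n)$ be a tower over $Y$. The map $Y_1\to Y$ lifts to a finite subcomplex of $\wti{Y}$, so $Y_1$ is unwindable by (1). Hence none of the finitely many lifts to $Y_1$ of an essential loop survives.

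(3) Isolated points are unwindable, so we may assume that only $1$-cells are added. Let $(Y_n')$ be a tower over $Y'$ and let $\lambda$ be an essential loop. After a homotopy inside the new edges, which lifts whenever $\lambda$ does, $\lambda$ either lies in $Y$ or has the form $p_1e_1\cdots p_le_l$. Here the $e_i$ are new edges and the $p_i$ are paths in $Y$. In the first case put $p_1=\lambda$. Let $\mathcal{L}$ be the finite set of essential loops in $Y$ that are concatenations of some of the $p_i$, each used at most once.

Let $Y_n\subset Y_n'$ be the preimage of $Y$. The map $H_1(Y_n)\to H_1(Y_n')$ is injective, so $H_1(Y_{n+1})\to H_1(Y_n)$ is zero. If a loop in $\mathcal{L}$ lifted to every $Y_n$, then by K\"onig's lemma it would have a compatible sequence of lifts, and the components containing these lifts would form a tower over $Y$. Since $Y$ is unwindable, we can therefore fix an $n$ such that no loop in $\mathcal{L}$ lifts to $Y_n$.

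Let $\Theta$ be the graph obtained from $Y_n'$ by collapsing each component of $Y_n$ to a point. Suppose that some lift of $\lambda$ to $Y_n'$ is null-homotopic in $\Theta$. If it contains a new edge, then, read cyclically, it contains a subpath $e\,p\,e^{-1}$ with $p$ a loop in $Y_n$. By the choice of $n$ the loop $p$ is inessential, so deleting this subpath does not change the free homotopy class in $X$. Repeating this, we end with a lift to $Y_n$ of a loop in $\mathcal{L}$, which is impossible.

So each of the finitely many lifts of $\lambda$ to $Y_n'$ is non-trivial in the free group $\pi_1(\Theta)$. A loop that comes from $Y_{n+m}'$ lies in the $m$-th derived subgroup of $\pi_1(\Theta)$, since the successive quotients of the derived series of a free group are torsion-free. Free groups are residually solvable, so $\lambda$ does not lift to $Y'_{n+m}$ for large $m$.
\end{proof}

%=====================================
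\subsection{The gluing theorem}

We call a pair $(N,R)$ of finite complexes \emph{harmless} if $Y\cup_fN$ is unwindable for every unwindable finite complex $Y$ and every attaching map $f\colon R\to Y$. We say that $N$ is \emph{visible} in $Y\cup_fN$ if the restriction $H^1(Y\cup_fN)\to H^1(N)$ is non-zero.

When $N$ is visible, it can be cut open by passing to an infinite cyclic cover. The next theorem says that under a numerical condition no other case has to be considered.

\begin{theorem}\label{thm:gluing}
Let $N$ be a finite connected complex and let $R$ be a subcomplex with components $R_1,\dots,R_k$, where $k\geq1$. Suppose that
\begin{enumerate}
\item each $R_s$ contains an essential loop,
\item $b_1(R)-b_1(N)\leq k-1$, and
\item $Y\cup_fN$ is unwindable whenever $Y$ is finite and unwindable and $N$ is visible in $Y\cup_fN$.
\end{enumerate}
Then $(N,R)$ is harmless.
\end{theorem}

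\begin{proof}
By the Mayer--Vietoris sequence, classes in $H^1(Y)$ and $H^1(N)$ that agree on $R$ come from a class in $H^1(Y\cup_fN)$. In particular, if $H^1(N)\to H^1(R)$ has a kernel, then $N$ is always visible and we are done. So we assume that this map is injective. By (2) there is then a linear map
\[
q\colon H^1(R)=\bigoplus_{s=1}^kH^1(R_s)\longrightarrow\Q^{k-1}
\]
whose kernel is the image of $H^1(N)$.

We will attach many copies of $N$ at once, indexed by a product. For finite sets $I_1,\dots,I_k$ we write $I=\prod_sI_s$ and $\widehat{I}_s=\prod_{t\neq s}I_t$. Elements of $I$ are denoted by $\ii=(i_1,\dots,i_k)$. For $0\leq r\leq k$, an \emph{$r$-configuration} consists of such sets, an unwindable finite complex $Z$, and the following data:
\begin{itemize}
\item for each $s>r$, a connected unwindable finite complex $Y_s$ and maps $f_{s,i}\colon R_s\to Y_s$ for $i\in I_s$;
\item for each $s\leq r$, maps $g_{s,\ii}\colon R_s\to Z$ for $\ii\in I$ and non-zero classes $u_{s,i}\in H^1(R_s)$ for $i\in I_s$.
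\end{itemize}
These are subject to one condition.
\begin{itemize}
\item[$(*)$] Let $x_1,\dots,x_r\colon I\to\Q$ be functions such that $x_s$ is independent of the $s$-th coordinate. Then there is a $\xi\in H^1(Z)$ with $g_{s,\ii}^*(\xi)=x_s(\ii)\,u_{s,i_s}$ for all $s\leq r$ and $\ii\in I$.
\end{itemize}
The \emph{total space} of the configuration is obtained from
\[
Z\ \sqcup\ \bigsqcup_{s>r}\big(Y_s\times\widehat{I}_s\big)
\]
by attaching a copy $N_\ii$ of $N$ for each $\ii\in I$. For $s\leq r$ the component $R_s\subset N_\ii$ is attached by $g_{s,\ii}$. For $s>r$ it is attached by $f_{s,i_s}$ to the copy of $Y_s$ indexed by $(i_t)_{t\neq s}$.

\begin{claim}
The total space of every $r$-configuration is unwindable.
\end{claim}

The claim is clear if $I$ is empty. We prove it in general by downward induction on $r$.

\smallskip
\emph{The case $r=k$.} For $E\subset I$ let $Z_E$ be the union of $Z$ and the $N_\ii$ with $\ii\in E$. It suffices to show that for every non-empty $E$ some $N_\ii$ with $\ii\in E$ is visible in $Z_E$. Indeed, (3) then shows by induction on $|E|$ that every $Z_E$ is unwindable.

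Choose $v_1,\dots,v_k\in\Q^{k-1}$ such that any $k-1$ of them form a basis. For an indeterminate $z$ we put
\[
w_s(\ii)=q(u_{s,i_s})+zv_s,\qquad
D_s(\ii)=(-1)^s\det\big(w_t(\ii)\big)_{t\neq s}\in\Q[z],
\]
where an empty determinant equals $1$. The polynomial $D_s(\ii)$ is non-zero and independent of $i_s$. Cramer's rule gives
\begin{equation}\label{equ:cramer}
\sum_{s=1}^kD_s(\ii)\,w_s(\ii)=0.
\end{equation}
Let $z^d$ be the largest power of $z$ that divides $D_s(\ii)$ for all $s$ and all $\ii\in E$. For $\ii\in I$ let $x_s(\ii)$ be the coefficient of $z^d$ in $D_s(\ii)$, and let $\xi\in H^1(Z)$ be a class given by $(*)$. For $\ii\in E$, the coefficient of $z^d$ in \eqref{equ:cramer} reads
\[
q\Big(\sum_{s=1}^kx_s(\ii)\,u_{s,i_s}\Big)=0.
\]
Hence $\xi$ extends over $Z_E$. By the choice of $d$ we have $x_s(\ii)\neq0$ for some $s$ and some $\ii\in E$. The extension is non-zero on the corresponding $N_\ii$.

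\smallskip
\emph{The case $r<k$.} Put $s=r+1$ and suppose that we have an $r$-configuration whose total space $P$ is not unwindable. Let $I_s^0$ be the set of those $i\in I_s$ for which $f_{s,i}$ is zero on $H_1$, and let $I_s^1=I_s\setminus I_s^0$. Replacing $I_s$ by $I_s^0$ gives another $r$-configuration. We denote its total space by $P^0$. Note that $P^0\subset P$ contains $Z$ and all of $Y_s\times\widehat{I}_s$.

We first show that $P^0$ is not unwindable. Pick $\psi\in H^1(Y_s)$ such that $u_{s,i}:=f_{s,i}^*(\psi)$ is non-zero for all $i\in I_s^1$. If $P^0$ were unwindable, then $P$ would be the total space of an $s$-configuration with $P^0$ in place of $Z$ and $I_s^1$ in place of $I_s$, contrary to the induction hypothesis. Only $(*)$ needs to be checked. Given $x_1,\dots,x_s$, extend $x_1,\dots,x_r$ by zero to the indices with $i_s\in I_s^0$. Take the resulting class on $Z$, the class $x_s\cdot\psi$ on $Y_s\times\widehat{I}_s$, and zero on the copies of $Y_t$ with $t>s$. These classes pull back to zero under all attaching maps in $P^0$, so they extend over $P^0$, as required.

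Now let $\wti{Y}_s$ be the free abelian cover of $Y_s$, with deck group $\Lambda$. Each $f_{s,i}$ with $i\in I_s^0$ lifts to $\wti{Y}_s$, and we index all these lifts by $I_s^0\times\Lambda$. The replacements
\[
Y_s\rightsquigarrow\wti{Y}_s,\qquad I_s^0\rightsquigarrow I_s^0\times\Lambda,\qquad Z\rightsquigarrow Z\times\Lambda
\]
turn $P^0$ into a regular cover of $P^0$ with deck group $\Lambda$. Every finite subcomplex of this cover lies in the total space of a configuration with data $Y_s'$, $I_s^0\times\Lambda'$ and $Z\times\Lambda'$, where $\Lambda'\subset\Lambda$ is finite and $Y_s'\subset\wti{Y}_s$ is finite and connected. This is again an $r$-configuration, since $(*)$ can be verified on each copy of $Z$ separately. By Lemma~\ref{lem:basic}~(2), one of these total spaces is not unwindable.

Iterating, we obtain a tower $Y_s\leftarrow Y_s'\leftarrow Y_s''\leftarrow\cdots$. The index sets never become empty, so at every stage one of the finitely many original maps $f_{s,i}$ lifts. Thus one of them lifts to all stages. By (1) this contradicts the unwindability of $Y_s$, and the claim is proved.

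\smallskip
Finally let $Y$ be finite and unwindable and let $f\colon R\to Y$ be an attaching map. We argue by downward induction on the number $a$ of components of $Y$ that meet $f(R)$. If $a=k$, then $Y\cup_fN$ is the total space of a $0$-configuration in which each $I_s$ has one element, and the claim applies.

If $a<k$, then we may assume that $R_1$ and $R_2$ map to the same component of $Y$. We form an infinite cyclic cover of $Y\cup_fN$ from $Y\times\Z$ and copies $N_j$ of $N$, by attaching $R_1\subset N_j$ to $Y\times\{j+1\}$ and the rest of $R\subset N_j$ to $Y\times\{j\}$. Up to translation, every finite subcomplex lies in
\[
\big(Y\times\{0,\dots,m+1\}\big)\cup N_0\cup\dots\cup N_m
\]
for some $m$. If we attach $N_0,\dots,N_m$ in this order, then each is attached to exactly $a+1$ components of the complex built before it. So this complex is unwindable by the induction hypothesis, and Lemma~\ref{lem:basic}~(2) finishes the proof.
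\end{proof}

We will need the following first application.

\begin{lemma}\label{lem:surface}
Let $S$ be a compact surface without closed components and let $B\subset\partial S$ be a compact $1$-manifold whose circle components are essential. Then $(S,B)$ is harmless.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. If $B\neq\partial S$, then $S$ deformation retracts to the union of $B$ and a graph, and Lemma~\ref{lem:basic}~(3) applies.

Suppose that $B=\partial S$ has $k$ components and that $S$ has genus $g$. Since $S$ is not a disk, we have $b_1(B)-b_1(S)=1-2g\leq k-1$. If $S$ is visible in $Y\cup_fS$, then there is an infinite cyclic cover in which all components of the preimage of $S$ are non-compact. Every finite subcomplex of this cover lies in a complex obtained from a finite subcomplex of a cover of $Y$ by attaching surfaces as in the first paragraph. By Lemma~\ref{lem:basic}~(2), condition (3) of Theorem~\ref{thm:gluing} holds.
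\end{proof}

%=====================================
\section{Towers over knot exteriors}\label{sec:sutured}

%=====================================
\subsection{Sutured manifolds}

We refer to~\cite{Ga83,Ju10} for the language of sutured manifolds. We suppress the sutures from the notation and write $R_\pm(N)$ for the positive and the negative part of $\partial N$. In this section all sutured manifolds $N$ are \emph{taut and balanced with $H_2(N)=0$}. In particular the surfaces $R_\pm(N)$ are incompressible and have no closed components, and $\chi(R_\pm(N))=\chi(N)$.

We denote by $\rk(N)$ the rank of the sutured Floer homology of $N$. We use it only as a complexity. The terms `reduced' and `horizontally prime' also enter only through the next theorem, which collects results of Juh\'asz from~\cite[Theorems~1.3 and~1.4, Sections~8 and~9]{Ju08} and~\cite[Sections~2 and~4--7]{Ju10}.

\begin{theorem}\label{thm:juhasz}
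The number $\rk$ is multiplicative under disjoint unions. We have $\rk(N)\geq1$, with equality if and only if $N$ is a product. For connected $N$ the following decompositions exist, and their results are again taut and balanced.
\begin{enumerate}
\item There is a decomposition of $N$ along a possibly empty union of incompressible product annuli into a reduced sutured manifold $N'$ with $\rk(N')\leq\rk(N)$.
\item If $N$ is not horizontally prime, then there is a horizontal surface $S$ that cuts $N$ into two non-products $N_1$ and $N_2$ with $R_-(N_1)=R_-(N)$, $R_-(N_2)=S$ and $\rk(N)=\rk(N_1)\cdot\rk(N_2)$.
\item Suppose that $N$ is reduced, horizontally prime and not a product. Then every non-zero $\alpha\in H^1(N;\Z)$ is dual to a groomed surface $S$ without closed components which decomposes $N$ into a sutured manifold $N'$ with $\rk(N')<\rk(N)$.
\end{enumerate}
\end{theorem}

Statement (3) combines two results of~\cite{Ju10}. Each face of the sutured Floer polytope is realized by a taut decomposition along any class that determines it, and under the given hypotheses the polytope has dimension $b_1(N)$. The faces determined by $\alpha$ and $-\alpha$ are therefore disjoint, and each carries positive rank.

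The only property of a groomed surface $S$ that we need is that the circles in $S\cap R_\pm(N)$ are non-trivial in $\pi_1(R_\pm(N))$, and thus in $\pi_1(N)$. It implies that the two copies of $S$ are $\pi_1$-injective subsurfaces of the incompressible surfaces $R_\pm(N')$. So in all three cases the components of the decomposed manifold are $\pi_1$-injective in $N$. They also have $H_2=0$, by the Mayer--Vietoris sequence, because the decomposing surfaces have no closed components.

\begin{proposition}\label{prop:sutured}
Let $N$ be a connected sutured manifold as above, with a $\pi_1$-injective map to $X$. Then $(N,R_-(N))$ is harmless.
\end{proposition}

\begin{proof}
We use induction on $\rk(N)$. Write $R=R_-(N)$, let $Y$ be finite and unwindable, and let $f\colon R\to Y$ be an attaching map. If $N$ is a product, then $Y\cup_fN$ deformation retracts to $Y$.

If $N'$ is as in Theorem~\ref{thm:juhasz}~(1), then $N$ deformation retracts to $R\cup N'$. So up to homotopy $Y\cup_fN$ is obtained from $Y$ by attaching the components of $N'$ along their negative boundaries. It therefore suffices to treat the case that $N$ is reduced.

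If $N$ is not horizontally prime, then we first attach the components of $N_1$ and then those of $N_2$, as in Theorem~\ref{thm:juhasz}~(2). All of them have smaller rank, so the induction hypothesis applies.

We are left with the case that $N$ is reduced, horizontally prime and not a product. We check the hypotheses of Theorem~\ref{thm:gluing}. No component of $R$ is a disk, since otherwise $N$ would be a product ball. So every component contains an essential loop. If $R$ has $k$ components, then
\[
b_1(R)-b_1(N)=\big(k-\chi(R)\big)-\big(1-\chi(N)\big)=k-1.
\]

Now suppose that $N$ is visible. Pick a class in $H^1(Y\cup_fN;\Z)$ whose restriction $\alpha$ to $N$ is non-zero, and let $S$ and $N'$ be as in Theorem~\ref{thm:juhasz}~(3). In the corresponding infinite cyclic cover of $Y\cup_fN$, the part over $N$ consists of copies $N_j'$ of $N'$ with $j\in\Z$, where $N_{j-1}'$ and $N_j'$ are glued along a copy $S_j$ of $S$. We choose the direction of the numbering so that $S_j$ belongs to the negative boundary of $N_j'$.

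Up to translation, every finite subcomplex of the cover lies in a complex
\[
Y'\cup S_0\cup N_0'\cup N_1'\cup\dots\cup N_m',
\]
where $Y'$ is a finite subcomplex of a cover of $Y$ that contains the images of all relevant attaching maps. We build this complex from left to right. The complex $Y'$ is unwindable. The surface $S_0$ is attached along $S\cap R$, which is harmless by Lemma~\ref{lem:surface}. Each $N_j'$ is attached along $S_j$ together with the part of its boundary that lies over $R$. Up to a collar this is $R_-(N_j')$, and the components of $N'$ are harmless by the induction hypothesis. So the complex is unwindable, and by Lemma~\ref{lem:basic}~(2) so is $Y\cup_fN$.
\end{proof}

%=====================================
\subsection{Knot exteriors are unwindable}

\begin{theorem}\label{thm:unwind}
Let $J$ be a knot. Every loop in $X_J$ that survives in some tower over $X_J$ is null-homotopic.
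\end{theorem}

\begin{proof}
We take $X=X_J$. Let $F$ be a Seifert surface of minimal genus and let $M$ be the complementary sutured manifold. It is connected, taut, balanced and $\pi_1$-injective in $X_J$, and $H_2(M)=0$ by Alexander duality.

Up to translation, every finite subcomplex of the infinite cyclic cover of $X_J$ lies in a union $F\cup M_0\cup\dots\cup M_m$, in which each copy $M_j$ of $M$ is attached along its negative boundary. The surface $F$ is homotopy equivalent to a graph, so it is unwindable by Lemma~\ref{lem:basic}~(3). The theorem now follows from Proposition~\ref{prop:sutured} and Lemma~\ref{lem:basic}~(2).
\end{proof}

%=====================================
\section{The coefficient group}\label{sec:group}

%=====================================
\subsection{Sofic locally indicable groups}

A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups surjects onto $\Z$. We denote by $\cS$ the class of groups that are both sofic and locally indicable.

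The class $\cS$ contains $\Z$. It is closed under subgroups, direct products, extensions with free abelian quotient, and ultraproducts. For soficity the first three properties are in~\cite{ES06}, and the last one holds because soficity is a condition on finite subsets. For local indicability the first three are immediate. The last one holds because a group is locally indicable if and only if it has a left order in which $g,h>1$ implies $gh^2>h$, see~\cite{Br84,Na10}.

For a connected complex $W$ with a base point we let $\rad(W)\subset\pi_1(W)$ be the intersection of the kernels of all homomorphisms to groups in $\cS$. The quotient $\pi_1(W)/\rad(W)$ lies in $\cS$.

\begin{lemma}\label{lem:radical}
Let $W$ be a finite connected complex and let $\lambda$ be a loop that represents an element of $\rad(W)$. Then $\lambda$ lifts to a finite connected subcomplex $W'$ of the free abelian cover of $W$ in such a way that the lift represents an element of $\rad(W')$.
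\end{lemma}

\begin{proof}
Since $\Z\in\cS$, the loop has a lift $\wti{\lambda}$ to the free abelian cover $\wti{W}$. Exhaust $\wti{W}$ by finite connected subcomplexes $W_1'\subset W_2'\subset\cdots$ containing $\wti{\lambda}$. Suppose that for each $m$ there is a homomorphism $\pi_1(W_m')\to C_m$ with $C_m\in\cS$ that does not kill $\wti{\lambda}$. The group $\pi_1(\wti{W})$ is the direct limit of the $\pi_1(W_m')$. So we obtain a homomorphism from $\pi_1(\wti{W})$ to a non-principal ultraproduct $C\in\cS$ of the $C_m$, and it does not kill $\wti{\lambda}$.

Let $U$ be the intersection of the $\pi_1(W)$-conjugates of its kernel. Then $\pi_1(\wti{W})/U$ embeds in a direct power of $C$. Hence $\pi_1(W)/U$ is an extension of a group in $\cS$ with free abelian quotient, and so it lies in $\cS$. The image of $\lambda$ in this group is non-trivial, a contradiction.
\end{proof}

%=====================================
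\subsection{The embedding theorem}

The proof of the following theorem is an infinite version of Howie's tower argument~\cite{Ho81}.

\begin{theorem}\label{thm:embedding}
Let $J$ be a knot. Let $W$ be obtained from $X_J$ by attaching finitely many $1$-cells and $2$-cells, and suppose that $H_2(W,X_J)=0$. Then the homomorphism $\pi_1(X_J)\to\pi_1(W)/\rad(W)$ is injective.
\end{theorem}

\begin{proof}
Let $\lambda$ be a loop in $X_J$ that represents an element of $\rad(W)$. Applying Lemma~\ref{lem:radical} repeatedly, we get a tower $W=W_0\leftarrow W_1\leftarrow\cdots$ with compatible lifts $\lambda_n$ of $\lambda$, where $W_{n+1}$ lies in the free abelian cover of $W_n$. Let $X_n\subset W_n$ be the preimage of $X_J$.

\begin{claim}
We have $H_2(W_n,X_n)=0$ for all $n$.
\end{claim}

The pair $(W_n,X_n)$ has no cells of dimension greater than two, so the claim says that its second boundary map is injective. Assume this for some $n$. Then the corresponding matrix has a non-zero minor of size equal to the number of $2$-cells. In the free abelian cover, with deck group $\Lambda$, the same minor is an element of the integral domain $\Q[\Lambda]$ with non-zero augmentation. So the second boundary map of the covering pair is injective, and so is its restriction to the chains of $(W_{n+1},X_{n+1})$. This proves the claim.

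It follows that each map $H_1(X_n)\to H_1(W_n)$ is injective, and therefore each map $H_1(X_{n+1})\to H_1(X_n)$ is zero. The components of the $X_n$ that contain the $\lambda_n$ thus form a tower over $X_J$ in which $\lambda$ survives. By Theorem~\ref{thm:unwind}, $\lambda$ is null-homotopic in $X_J$.
\end{proof}

%=====================================
\section{Duality for the exterior of a ribbon concordance}\label{sec:duality}

%=====================================
\subsection{The $L^2$-torsion over a sofic group}

Let $\Gamma$ be a countable sofic group. Every matrix $B$ over $\Z[\Gamma]$, square or not, is of determinant class, and its Fuglede--Kadison determinant satisfies
\begin{equation}\label{equ:det}
\fk(B)\geq1.
\end{equation}
This is a theorem of Elek--Szab\'o~\cite{ES05}.

Let $(Y,Z)$ be a pair of finite complexes with $Y$ connected, and let $\gamma\colon\pi_1(Y)\to\Gamma$ be a homomorphism. The pair is \emph{$L^2$-acyclic} if all $L^2$-Betti numbers of the corresponding chain complex over $\Z[\Gamma]$ vanish. In that case, with the convention of~\cite{DFL14}, its $L^2$-torsion is
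\[
\tautwo(Y,Z,\gamma)=\prod_i\fk(\partial_i)^{(-1)^i}\in\mathbb{R}_{>0}.
\]
By \eqref{equ:det}, invertible matrices over $\Z[\Gamma]$ have determinant one. So the torsion is a homotopy invariant, and it does not depend on an Euler structure. We use the same letter $\gamma$ for the induced homomorphisms on subspaces.

We need the following known results.

\begin{theorem}\label{thm:l2}
\begin{enumerate}
\item If two terms in a short exact sequence of finite based chain complexes over $\Z[\Gamma]$ with compatible bases are $L^2$-acyclic, then so is the third. In that case the torsion of the middle term is the product of the other two.
\item If $J$ is a knot and $\gamma\colon\pi_1(X_J)\to\Gamma$ is injective, then $X_J$ is $L^2$-acyclic and $\tautwo(X_J,\gamma)=\exp(\Vol(J)/6\pi)$.
\item A circle or a torus whose fundamental group has infinite image in $\Gamma$ is $L^2$-acyclic with torsion $1$.
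\item Suppose that $\Gamma$ is locally indicable. If $A$ is an $n\times n$-matrix over $\Z[\Gamma]$ whose image under the augmentation has non-zero determinant, then $A$ is injective with dense image on $\ell^2(\Gamma)^n$.
\item If a compact connected $m$-manifold $W$ is $L^2$-acyclic, then so is the pair $(W,\partial W)$, and
\[
\tautwo(W,\partial W,\gamma)=\tautwo(W,\gamma)^{(-1)^{m+1}}.
\]
\end{enumerate}
\end{theorem}

For (1) see~\cite[Theorem~3.35]{Lu02}. Statement (2) is the theorem of L\"uck--Schick~\cite{LS99} together with the invariance of the torsion under induction, see~\cite[Theorems~3.93, 4.1 and~4.3]{Lu02}. For (3) see~\cite[Chapter~3]{Lu02} and~\cite[Lemma~5.1]{DFL14}. Statement (4) is due to Jaikin-Zapirain and L\'opez-\'Alvarez, who show in~\cite[Section~8]{JL20} that the von Neumann rank of a matrix over a locally indicable group is at least the rank of its augmentation. Finally, (5) is the duality theorem~\cite[Theorem~4.2]{DFL14}, applied to the one-dimensional representation $\gamma$, which equals its own dual.

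%=====================================
\subsection{Proof of Theorem~\ref{thm:foxmilnor}}

Let $W$ be the exterior of a ribbon concordance from $J$ to $K$. Its boundary is the union of $X_J$ and $X_K$ along a thickened torus. By Alexander duality the inclusions of $X_J$ and $X_K$ into $W$ induce isomorphisms on integral homology. The ribbon condition implies that $W$ is obtained from $X_J\times[0,1]$ by attaching $1$-handles and $2$-handles~\cite[Section~3]{Go81}, necessarily the same number of each.

We put $\Gamma=\pi_1(W)/\rad(W)\in\cS$ and let $\gamma$ be the projection. Since $\Z\in\cS$, the abelianization $\pi_1(W)\to\Z$ factors through $\gamma$. In particular the meridians have infinite order in $\Gamma$.

By Theorem~\ref{thm:embedding}, $\gamma$ is injective on $\pi_1(X_J)$. So $X_J$ is $L^2$-acyclic and
\begin{equation}\label{equ:vol}
\tautwo(X_J,\gamma)=\exp\big(\Vol(J)/6\pi\big).
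\end{equation}
The chain complex of $(W,X_J)$ consists of a single square matrix $A$ over $\Z[\Gamma]$, which maps degree two to degree one. Its augmentation is invertible, because $H_*(W,X_J;\Z)=0$. By Theorem~\ref{thm:l2}~(4) the pair is $L^2$-acyclic. Hence $W$ is $L^2$-acyclic and
\begin{equation}\label{equ:W}
\tautwo(W,\gamma)=\tautwo(X_J,\gamma)\cdot\fk(A).
\end{equation}

Now we apply duality with $m=4$. It shows that $(W,\partial W)$ is $L^2$-acyclic with torsion $\tautwo(W,\gamma)^{-1}$. By Theorem~\ref{thm:l2}~(1), $\partial W$ is $L^2$-acyclic and
\begin{equation}\label{equ:square}
\tautwo(\partial W,\gamma)=\frac{\tautwo(W,\gamma)}{\tautwo(W,\partial W,\gamma)}=\tautwo(W,\gamma)^2.
\end{equation}
The torus between $X_J$ and $X_K$ is $L^2$-acyclic with torsion $1$. So the Mayer--Vietoris sequence shows that $X_K$ is $L^2$-acyclic and that
\begin{equation}\label{equ:mv}
\tautwo(\partial W,\gamma)=\tautwo(X_J,\gamma)\cdot\tautwo(X_K,\gamma).
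\end{equation}
Equations \eqref{equ:W}, \eqref{equ:square} and \eqref{equ:mv} give $\tautwo(X_K,\gamma)=\tautwo(X_J,\gamma)\cdot\fk(A)^2$. Together with \eqref{equ:vol} this is the desired formula. \qed

%=====================================
\section{The volume bound}\label{sec:proof}

%=====================================
\subsection{Proof of Theorem~\ref{mainthm}}

We restate the theorem before proving it.

\medskip
\noindent\textbf{Theorem~\ref{mainthm}.} \emph{Let $K$ be a non-trivial knot. Then every predecessor $J$ of $K$ satisfies}
\[
\Vol(J)\leq 6\pi\log(2)\cdot\big(c(K)-1\big).
\]

\begin{proof}
Let $\gamma\colon\pi_1(X_K)\to\Gamma$ be as in Theorem~\ref{thm:foxmilnor}. By \eqref{equ:det} we have
\begin{equation}\label{equ:main}
\Vol(J)\leq6\pi\log\tautwo(X_K,\gamma).
\end{equation}
Put $n=c(K)-1$. It remains to prove the following estimate.

\begin{claim}
We have $\tautwo(X_K,\gamma)\leq2^n$.
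\end{claim}

The exterior $X_K$ is homotopy equivalent to the $2$-complex of a Wirtinger presentation with $n+1$ generators and $n$ relators. The circle given by the last generator is $L^2$-acyclic with torsion $1$. Hence $\tautwo(X_K,\gamma)=\fk(P)$, where $P$ is the image under $\gamma$ of the Fox matrix with the last column removed. This $n\times n$-matrix is injective on $\ell^2(\Gamma)^n$.

A relator $x_ix_jx_i^{-1}x_k^{-1}$ contributes the terms $1-\gamma(x_k)$, $\gamma(x_i)$ and $-1$ to the columns $i$, $j$ and $k$ of its row. The elements $\gamma(x_i)$ and $\gamma(x_k)$ are non-trivial, so any two of these four signed group elements that fall on the same basis vector have opposite signs. Thus every row of $P$ has $\ell^2$-norm at most $2$, and the von Neumann trace satisfies $\tr(PP^*)\leq4n$. Jensen's inequality for the spectral measure of $PP^*$ now gives
\[
\log\fk(P)=\tfrac12\tr\log(PP^*)\leq\frac n2\log\frac{\tr(PP^*)}{n}\leq n\log2.
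\]
This proves the claim and the theorem.
\end{proof}

%=====================================
\subsection{Triangulations and short geodesics}

Any other finite model of $X_K$ can take the place of a diagram.

\begin{theorem}\label{thm:triangulation}
If $X_K$ has a triangulation with $n$ triangles, then every predecessor $J$ of $K$ satisfies $\Vol(J)\leq3\pi\log(10)\cdot n$.
\end{theorem}

\begin{proof}
Let $\gamma$ be as in Theorem~\ref{thm:foxmilnor} and let $B$ be the matrix of the second boundary map of the triangulation. It has $n$ rows, each of $\ell^2$-norm at most $3$. Applying \eqref{equ:det} to the other two boundary maps and then using Jensen's inequality, we get
\[
\log\tautwo(X_K,\gamma)\leq\log\fk(B)\leq\tfrac12\tr\log(1+BB^*)\leq\frac n2\log10.
\]
The theorem follows from \eqref{equ:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thick}]
Let $L$ be a hyperbolic knot with systole at least $\epsilon$. For a small enough Margulis constant, depending only on $\epsilon$, the thick part of $S^3\setminus L$ is homeomorphic to $X_L$. By a theorem of J\o rgensen and Thurston, see~\cite{KR11}, $X_L$ therefore has a triangulation with at most $C_\epsilon'\cdot\Vol(L)$ simplices, where $C_\epsilon'$ depends only on $\epsilon$.

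Taking $L=K$ and applying Theorem~\ref{thm:triangulation} proves (2). For (1) we take $L=J$. The predecessors of a fixed knot have bounded volume by Theorem~\ref{thm:triangulation}, so there are only finitely many possibilities for $X_J$. By~\cite{GL89} each of them is the exterior of only finitely many knots.
\end{proof}

\end{document}
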